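# Borel solvability of local problems on trees is Σ¹₂-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the set of locally checkable labeling problems that are Borel solvable on a nonabelian free group, or on $d$-regular forests with $d\ge3$, is $\Sigma^1_2$-complete. The Baire hierarchy of such problems on $\mathbb F_2$ has length exactly $\delta^1_2$, which refutes a conjecture of Weilacher. We also construct a problem with projective but no Borel solutions, and finitely generated groups whose hierarchies have arbitrarily large countable length.

## 1. Introduction

A *locally checkable labeling problem* (LCL) on a countable group $\Gamma$ consists of a finite label set $\Lambda$, a finite window $W\subseteq\Gamma$, and a set of forbidden patterns in $\Lambda^W$. A *solution* on a free action $\Gamma\curvearrowright X$ is a map $c:X\to\Lambda$ such that no pattern $(c(wx))_{w\in W}$ is forbidden. The class $\mathsf{BOREL}(\Gamma)$ consists of the LCLs that have a Borel solution on every free Borel action. The class $\mathsf{BOREL}(T_d)$ is its analogue for $d$-regular acyclic Borel graphs (Section 8).

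A *$\Gamma$-space* is a nonempty zero-dimensional Polish space with a free continuous action of $\Gamma$. An LCL is in $\mathsf{BAIRE}_\alpha(\Gamma)$ if every $\Gamma$-space has a solution of Baire class $\alpha$, that is, one with $\mathbf\Delta^0_{1+\alpha}$ fibers.

### Previous results

Borel solvability is completely classified on $\mathbb Z$ and on $2$-regular forests [GR, C]. Continuous solvability is characterized by distributed algorithms [Be1], and Bernshteyn singled out a Borel analogue as a central open problem [Be2, Problem 2.13]. On regular trees, Brandt, Chang, Grebík, Grunau, Rozhoň and Vidnyánszky [B+1] present a combinatorial characterization of Baire measurable solvability and a necessary condition for Borel solvability.

Weilacher [W] proved that $\mathsf{BAIRE}_n(\mathbb F_2)\subsetneq\mathsf{BAIRE}_{n+1}(\mathbb F_2)$ for all finite $n$. He asked where the hierarchy stops, and conjectured that its finite levels exhaust $\mathsf{BOREL}(\mathbb F_2)$.

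Two kinds of hardness results are known. For a fixed coloring problem, the set of *Borel graphs* that admit a Borel solution can be $\mathbf\Sigma^1_2$-complete [TV], even among regular forests [B+2]. There the complexity is carried by the infinite graph. Reznik [R] proved that constant-time distributed solvability on trees is undecidable. His problems are all solvable in $O(\log^*n)$ rounds, and hence Borel solvable. To my knowledge, it was not known whether $\mathsf{BOREL}(\mathbb F_2)$ or $\mathsf{BOREL}(T_d)$, $d\ge 3$, is decidable.

### New results

We regard sets of LCLs as sets of integers. Completeness refers to computable many-one reductions.

**Theorem A.** *The sets $\mathsf{BOREL}(\mathbb F_n)$ for $n\ge2$, and $\mathsf{BOREL}(T_d)$ for $d\ge3$, are $\Sigma^1_2$-complete.*

Thus Borel solvability has no $\Pi^1_2$ characterization. In particular, it is not equivalent to any arithmetical statement about finite trees or distributed algorithms.

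Recall that $\delta^1_2$ is the supremum of the order types of the lightface $\Delta^1_2$ well-orderings of $\mathbb N$.

**Theorem B.** *The least $\alpha$ with $\mathsf{BAIRE}_\alpha(\mathbb F_2)=\mathsf{BOREL}(\mathbb F_2)$ is $\delta^1_2$. For every infinite computable ordinal $\alpha$, some LCL lies in $\mathsf{BAIRE}_\alpha(\mathbb F_2)$ and in no lower class.*

**Theorem C.** *There is an LCL outside $\mathsf{BOREL}(\mathbb F_2)$ that has a $\sigma(\mathbf\Sigma^1_1)$-measurable, hence projective, solution on every free Borel action.*

**Theorem D.** *For every $\alpha<\omega_1$ there is a finitely generated group $\Gamma$ with $\mathsf{BAIRE}_\alpha(\Gamma)\ne\mathsf{BOREL}(\Gamma)$.*

These theorems are proved in ZFC. They answer all the questions in [W] except the one about $\mathbb Z^n$.

### Method

We first allow problems with integer inputs, and show that they can express systems of inequalities between ordinals (Section 4). This builds on Marks's determinacy method [M1, M2] and on two ideas from [W]: combining Marks's game with Wadge's, and using $2$-coloring to penalize a false existential claim.

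The main step is to eliminate the integer inputs (Sections 5 and 6). As in distributed computing [Ba+], we let the input contain a computation and let the solver expose errors in it. The difficulty is that a local rule on a tree cannot compare the sizes of two finite sets. We show that a *Borel* solver can nevertheless certify that the sizes differ, by a Hilbert hotel construction, and cannot always forge such certificates when the sizes agree.

## 2. Problems with inputs

A *problem* $P$ on $\Gamma$ has a countable discrete input alphabet $\Sigma$, a finite output alphabet $\Lambda$, a finite window $W$, and a forbidden set $\mathcal F\subseteq\Sigma^W\times\Lambda^W$. An *instance* is a $\Gamma$-space $X$ with a continuous map $\iota:X\to\Sigma$. A solution is a map $c:X\to\Lambda$ such that $(\iota,c)$ has no forbidden pattern. LCLs are the case $|\Sigma|=1$.

The *rank* $\operatorname{rk}P$ is the least $\alpha<\omega_1$ such that every instance has a solution of Baire class $\alpha$. It is $\infty$ if there is no such $\alpha$. We call $P$ *$\sigma$-solvable* if every instance has a $\sigma(\mathbf\Sigma^1_1)$-measurable solution.

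Neither notion changes if $\Sigma$ is replaced by a countable set mapping onto it. We call $P$ *effective* if $\Sigma=\mathbb N$ and $\mathcal F$ is computably enumerable.

If $\Gamma\le\Delta$, a $\Gamma$-space $X$ has an *induced* $\Delta$-space $\Delta\times_\Gamma X$. This is the disjoint union of clopen copies $\delta X$ of $X$, one for each coset $\delta\Gamma$.

**Lemma 2.1.**

1. *$\operatorname{rk}P<\infty$ if and only if every free Borel action with a Borel input has a Borel solution. The analogous statement holds for $\sigma$-solvability.*
2. *If $\operatorname{rk}P<\infty$, a $\Gamma$-space with an input of finite Baire class $k$ has a solution of class $k+\operatorname{rk}P$.*
3. *Viewing $P$ as a problem on a countable group $\Delta\ge\Gamma$ preserves rank and $\sigma$-solvability.*

*Proof.* Every $\Gamma$-space has a continuous equivariant map to the free part of $(2^\omega)^\Gamma$, and every free Borel action has a Borel one [W, §2]. The product of this free part with $\Sigma^\Gamma$ is therefore a universal instance. Pulling back a solution from it gives (1) and (2). For (3), use restriction and induction of actions. ∎

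We say that $Q$ *simulates* $P$ if $Q$ is $\sigma$-solvable whenever $P$ is, and
$$\operatorname{rk}P\le\operatorname{rk}Q\le k+\operatorname{rk}P\quad\text{for some finite }k.$$
The two problems may be on different groups. Simulation is transitive. It preserves Borel solvability and unsolvability, and it preserves infinite ranks exactly.

**Theorem 2.2 (Simulation).** *From an effective problem on $\mathbb F_2$ one can compute an LCL on $\mathbb F_2$ that simulates it.*

This is proved in Section 6.

Throughout, $F$ is the aperiodic part of $\mathbb N^{\mathbb Z}$, with the shift $(az)(n)=z(n+1)$. We use the following standard fact.

**Fact 2.3.** *No comeager invariant Borel subset of $F$ has a Borel proper $2$-coloring.*

Indeed, each color class would be $a^2$-invariant, hence meager or comeager, while $a$ exchanges the two classes.

## 3. A gluing principle

We need a version of Marks's games that allows types and feedback. Let $\Gamma_0,\Gamma_1$ be countable groups, let $Z_i$ be a $\Gamma_i$-space, and let $t_i:Z_i\to V$ be continuous surjections onto a countable set of *types*. Give $2^\omega$ its usual metric, and give function spaces the supremum metric.

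**Proposition 3.1.** *There are a $(\Gamma_0*\Gamma_1)$-space $Y$, continuous $\Gamma_i$-equivariant maps $p_i:Y\to Z_i$ with $t_0p_0=t_1p_1$, continuous maps $r_i:Y\to2^\omega$, and a relation "side $i$ forces $S$ at $v$", with the following properties.*

**(Dichotomy)** *If $S\subseteq Y$ is Borel and side $i$ does not force $S$ at $v$, then side $1-i$ forces $Y\setminus S$ at $v$.*

**(Gluing around side $i$)** *Let $Z$ be a $\Gamma_i$-space and let $q:Z\to Z_i$ be continuous and equivariant. Suppose that $z\mapsto S_z$ is locally constant and that side $1-i$ forces $S_z$ at $t_iq(z)$. Let $\Psi$ be a $\frac12$-Lipschitz self-map of $C(Z,2^\omega)$. Then there is a continuous $\Gamma_i$-equivariant $f:Z\to Y$ with*
$$p_if=q,\qquad f(z)\in S_z\ \text{ for all }z,\qquad r_if=\Psi(r_{1-i}f).$$

When we do not mention types, there is only one. When we do not mention $\Psi$, it is constant.

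*Proof.* **The space.** Put $\Gamma=\Gamma_0*\Gamma_1$. Let $\widetilde Z_i=Z_i\times(2^\omega)^{\Gamma_i}$, with the action $g(z,m)=(gz,m(\,\cdot\,g))$. The type of $(z,m)$ is $t_i(z)$, and its *message* is $m(1)$.

Let $U$ be the space of pairs $u=(u_0,u_1)$ of maps $u_i:\Gamma\to\widetilde Z_i$ such that:

- $u_i(g\gamma)=gu_i(\gamma)$ for all $g\in\Gamma_i$ and $\gamma\in\Gamma$;
- $u_0(\gamma)$ and $u_1(\gamma)$ have the same type for all $\gamma$.

The group $\Gamma$ acts by $(\delta u)(\gamma)=u(\gamma\delta)$, and each $\Gamma_i$ acts freely. Let $Y$ be the free part of $U$, a $G_\delta$ set. Let $p_i(u)$ be the $Z_i$-coordinate of $u_i(1)$, and let $r_i(u)$ be its message. Gluing will show that $Y\neq\emptyset$.

**The nonfree part.** Following [M1], we construct a Borel map $\beta:U\setminus Y\to2$ such that
$$\text{every $\Gamma_i$-orbit in $U\setminus Y$ contains a point with }\beta=i.\tag{1}$$
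Form the bipartite multigraph whose vertices are the $\Gamma_0$-orbits and the $\Gamma_1$-orbits, each point $u$ being an edge from $\Gamma_0u$ to $\Gamma_1u$. Every component outside $Y$ contains a cycle. Choose a maximal Borel family of pairwise edge-disjoint cycles [KM, Lemma 7.3]. Color each of them alternately with $0$ and $1$, and let $C$ be their union.

For any other $u\notin Y$, let $D(u)$ be the least number of syllables of a $\gamma$ with $\gamma u\in C$. Take the least $j$ such that $\Gamma_ju$ contains a point with smaller $D$, and put $\beta(u)=1-j$. A $\Gamma_i$-orbit that meets $C$ sees both colors. In a $\Gamma_i$-orbit that misses $C$, a point minimizing $D$ has $\beta=i$. This proves (1).

**Halves.** Let $R_i$ consist of $1$ and the reduced words whose rightmost syllable lies in $\Gamma_i$. The *$i$-half* of $u$ is the function $h_i(u)$ on $R_i$ defined as follows. Its value at $1$ is $u_i(1)$. Its value at a word $\gamma$ with leftmost syllable in $\Gamma_j$ is $u_{1-j}(\gamma)$.

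Together, the two halves record $u_j$ at exactly one point of each coset $\Gamma_j\gamma$. Each type condition at $\gamma\ne1$ involves only one half. Hence the set of $u$ of type $v$ at $1$ is identified with a product $H_0^v\times H_1^v$ of closed sets of halves. These sets are nonempty because the $t_i$ are onto. We also have
$$h_i(u)(\gamma g)=h_{1-i}(gu)(\gamma)\qquad(g\in\Gamma_i\setminus\{1\},\ \gamma\in R_{1-i}).\tag{2}$$

Give the nonidentity elements of $\Gamma_0$ and $\Gamma_1$ distinct positive integer weights. Let $|\gamma|$ be the total weight of the reduced word $\gamma$. Give $Z_i$ a compatible complete ultrametric with values in $\{0\}\cup\{2^{-n}:n\ge0\}$. Use the maximum metric on binary products, and use $\sup_\gamma2^{-|\gamma|}d(h(\gamma),h'(\gamma))$ on products indexed by subsets of $\Gamma$. This gives compatible ultrametrics of the same kind on $\widetilde Z_i$ and $H_i^v$.

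**The games.** Say that side $i$ *forces $S$ at $v$* if there is a $1$-Lipschitz map $\sigma:H_{1-i}^v\to H_i^v$ such that the point with halves $h$ and $\sigma(h)$ always lies in $S\cup\beta^{-1}(i)$.

Consider the game in which the two sides alternately choose nested open balls in their spaces $H_i^v$, of radius $2^{-n}$ in round $n$. Side $i$ wins if the resulting point lies in $S\cup\beta^{-1}(i)$. This is a Borel game with countably many moves, so it is determined [Ma]. A strategy for either side induces a $1$-Lipschitz map. This proves the dichotomy.

**Gluing.** Choose maps $\sigma_z$ witnessing the hypothesis, depending only on $(S_z,t_iq(z))$. Let $\mathcal E$ be the nonempty complete metric space of continuous maps $e$ on $Z$ with $e(z)\in H_{1-i}^{t_iq(z)}$.

For $e\in\mathcal E$, let $s_e(z)$ be the message of $e(z)(1)$. Define an equivariant map $q_e:Z\to\widetilde Z_i$ and halves $\hat e(z)\in H_i^{t_iq(z)}$ by
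$$q_e(z)=\bigl(q(z),((\Psi s_e)(gz))_{g\in\Gamma_i}\bigr),\qquad \hat e(z)(1)=q_e(z),\qquad \hat e(z)(\gamma g)=e(gz)(\gamma),$$
with $g$ and $\gamma$ as in (2). The map $e\mapsto\hat e$ is $\frac12$-Lipschitz, since $\Psi$ is and since $|\gamma g|>|\gamma|$. By the contraction principle, some $e\in\mathcal E$ satisfies $e(z)=\sigma_z(\hat e(z))$ for all $z$.

Let $f(z)\in U$ have halves $\hat e(z)$ and $e(z)$. By (2), it is the unique $u$ such that $u_i(1)=q_e(z)$ and $h_{1-i}(gu)=e(gz)$ for all $g\in\Gamma_i$. Hence $f$ is equivariant. It is also continuous, and $f(z)\in S_z\cup\beta^{-1}(1-i)$.

If $f(z)\notin Y$, then $\beta=1-i$ on its whole $\Gamma_i$-orbit, contradicting (1). So $f(z)\in S_z$. The two identities follow from the definition of $q_e$. ∎

## 4. Systems of ordinal inequalities

A *system* $\mathcal S$ has a countable set $V=V_0\sqcup V_1$ of variables and a countable list of clauses. A *clause of side $i$* has the form
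$$(u_0<v_0)\vee(u_1<v_1)\vee(u_2<v_2),\qquad u_j\in V_{1-i},\quad v_j\in V_i.$$
Shorter clauses are obtained by repeating a disjunct. The *height* $\operatorname{ht}\mathcal S$ is the least $\alpha$ such that some assignment $\rho:V\to[0,\alpha]$ satisfies all clauses. It is $\infty$ if no ordinal assignment does, and it is countable otherwise.

We define a problem $P_{\mathcal S}$ on $\mathbb F_2=\langle a_0\rangle*\langle a_1\rangle$.

The input at $x$ consists of a *type* $t(x)\in V$ and, for $i=0,1$, a *track* $\ell_i(x)\in\{0,1,2\}$ and an *instruction* $k_i(x)$. The instruction is either a constant bit or the index of a clause of side $i$.

The output consists of a bit $y(x)$ and, for $i=0,1$, values $j_i(x)\in\{0,1,2\}$ and $m_i(x)\in\{0,1,N\}$. The first rule is:

- **(P1)** If $k_i(x)$ is a constant bit and $t(x)\in V_i$, then $y(x)$ equals that bit.

If $k_i(x)$ is a clause, let $u<v$ be its disjunct number $j_i(x)$. Call $x$ an *$i$-witness* if $\ell_i(x)=j_i(x)$, $t(x)=u$ and $y(x)=1$. In this case we require:

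- **(P2)** If $t(x)=v$, then $y(x)=1$ if and only if $m_i(x)=N$.
- **(P3)** If $x$ is an $i$-witness, then $m_i(x)\ne N$.
- **(P4)** Suppose $k_i(a_ix)=k_i(x)$. Then $j_i(a_ix)=j_i(x)$, and $m_i(a_ix)=N$ if and only if $m_i(x)=N$. Moreover, $m_i(a_ix)\ne m_i(x)$ unless $m_i(x)=N$ or $x$ is an $i$-witness.

Informally, each $a_i$-line selects a disjunct $u<v$. It then computes its bits of type $v$ as the NOR of its bits of type $u$.

**Theorem 4.1.** *$P_{\mathcal S}$ is $\sigma$-solvable, and $\operatorname{rk}P_{\mathcal S}=\operatorname{ht}\mathcal S$.*

### Constructing solutions

Fix an instance. Choose one disjunct of every clause, and let $j_i$ record this choice. An *$i$-block* is a maximal interval of an $a_i$-orbit on which $k_i$ is constant.

Call a point $x$ with $t(x)\in V_i$ a *gate* if $k_i(x)$ is a clause whose chosen disjunct has right side $t(x)$. At nongates, define $y$ by (P1), or as $0$ if (P1) does not apply. At gates we want
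$$y(x)=1\iff\text{the $i$-block of $x$ contains no $i$-witness}.\tag{3}$$

Any such $y$ extends to a solution. Where $k_i$ is a constant bit, put $j_i=m_i=0$. On the other blocks, put $m_i=N$ if there is no witness. If there is one, let $m_i(x)$ be the parity of the least $n\ge0$ such that $a_i^nx$ is a witness in the block. When no such $n$ exists, use $a_i^{-n}x$ instead.

Complementing $y$ on $t^{-1}(V_1)$ turns (3) into the fixed point equation of a monotone Borel operator on each orbit. Its least fixed point is coanalytic: $x$ belongs to it exactly when $x$ belongs to every subset of its orbit that is closed under the operator. The resulting solution is $\sigma(\mathbf\Sigma^1_1)$-measurable.

Now suppose that $\rho:V\to[0,\alpha]$ satisfies $\mathcal S$, and choose true disjuncts. Then (3) defines $y$ on $t^{-1}(v)$ by recursion on $\rho(v)$.

By induction, $y$ has class $\rho(v)$ on $t^{-1}(v)$. Indeed, on the clopen set of gates with a given clause, whose chosen disjunct is $u<v$, condition (3) is in $\mathbf\Pi^0_{1+\rho(u)}\subseteq\mathbf\Delta^0_{1+\rho(v)}$. Similarly, where $k_i$ is that clause, the fibers of $m_i$ are finite Boolean combinations of $\mathbf\Sigma^0_{1+\rho(u)}$ sets. Piecing functions together over a countable clopen partition preserves Baire class. Thus $\operatorname{rk}P_{\mathcal S}\le\alpha$.

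### Extracting ordinals from a solution

Suppose that $\operatorname{rk}P_{\mathcal S}=\alpha<\infty$. Let $K_i$ be the countable discrete set consisting of the clauses of side $i$ and the clopen subsets of $2^\omega$. Apply Proposition 3.1 to
$$Z_i=F\times(V\times3)^{\mathbb Z}\times K_i,$$
where $a_i$ shifts the first two factors. The type and the track are read at position $0$ of the middle factor.

This gives $Y$ inputs $t$ and $\ell_i$. If the $K_i$-coordinate of $p_i(x)$ is a clause, let $k_i(x)$ be that clause. If it is a clopen set $B$, let $k_i(x)$ be the bit $1_B(r_{1-i}(x))$. These inputs are continuous. Fix a solution of class $\alpha$.

For $v\in V_i$, let $\mathcal I(v)$ be the family of Borel sets $B\subseteq2^\omega$ such that side $i$ forces
$$\{x: y(x)=1_B(r_{1-i}(x))\}$$
at $v$.

**Claim 1.** *$\mathcal I(v)$ contains all clopen sets, and $\mathcal I(v)\subseteq\mathbf\Delta^0_{1+\alpha}$.*

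If a clopen set $B$ is not in $\mathcal I(v)$, then side $1-i$ forces $\{y\ne1_B\circ r_{1-i}\}$ at $v$. Glue around side $i$ with $Z=F$, all types equal to $v$, and $K_i$-coordinate $B$. The result violates (P1).

Next let $B\in\mathcal I(v)$. Glue around side $1-i$ with $Z=F\times2^\omega$, the action on $2^\omega$ being trivial, and with all types equal to $v$. Let $\Psi$ be constant, with value $(z,r)\mapsto r$. Then $y(f(z,r))=1_B(r)$. Fixing $z$ shows that $B\in\mathbf\Delta^0_{1+\alpha}$. This proves Claim 1.

Let $\rho(v)$ be the least $\xi$ with $\mathbf\Pi^0_{1+\xi}(2^\omega)\not\subseteq\mathcal I(v)$. By Claim 1, $\rho(v)\le\alpha$.

**Claim 2.** *$\rho$ satisfies $\mathcal S$.*

Suppose that a clause $k$ of side $i$ has $\rho(v_j)\le\rho(u_j)$ for all $j<3$. Choose $A_j\in\mathbf\Sigma^0_{1+\rho(v_j)}$ whose complement is not in $\mathcal I(v_j)$. By the dichotomy, side $1-i$ forces $\{y=1_{A_j}\circ r_{1-i}\}$ at $v_j$.

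Write $A_j=\bigcup_nA_{j,n}$, where each $A_{j,n}$ is clopen or lies in some $\mathbf\Pi^0_{1+\xi}$ with $\xi<\rho(v_j)$. Then $0^\frown A_{j,n}\in\mathcal I(u_j)$.

Let $J$ be the alphabet of symbols $(j,*)$ and $(j,n,e)$, with $j<3$, $n\in\mathbb N$ and $e\in\mathbb Z$. Identify $J$ with $\mathbb N$. Let $Z$ be the set of $z\in J^{\mathbb Z}$ in which every symbol occurs and which satisfy
$$\forall p\in\mathbb Z\ \ \forall j,n\ \ \exists e\quad z(p-e)=(j,n,e).\tag{4}$$
This is an invariant dense $G_\delta$ subset of $F$.

Glue around side $i$. The map $q$ has first coordinate $z$ and last coordinate $k$. Its middle coordinate and the remaining data are as follows.

- If $z(0)=(j,*)$, use type $v_j$ and track $j$. Put $S_z=\{y=1_{A_j}\circ r_{1-i}\}$ and $(\Psi r)(z)=0^\omega$.
- If $z(0)=(j,n,e)$, use type $u_j$ and track $j$. Put $S_z=\{y=1_B\circ r_i\}$, where $B=0^\frown A_{j,n}$ if $z(e)=(j,*)$ and $B=\emptyset$ otherwise. Put $(\Psi r)(z)=0^\frown r(a_i^ez)$.

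Let $f$ be the resulting map, and put $r=r_{1-i}f$. In the first case, $y(f(z))=1$ exactly when $r(z)\in A_j$. In the second case, $y(f(z))=1$ exactly when $z(e)=(j,*)$ and $r(a_i^ez)\in A_{j,n}$. By (4), the following are therefore equivalent on each orbit in $Z$, for each $j$:

1. Some point with symbol $(j,*)$ has $y\circ f=1$.
2. Some point with a symbol $(j,n,e)$ has $y\circ f=1$.

Take $j$ to be the value of $j_i\circ f$, which is constant on the orbit by (P4). By (P2), the first statement says that $m_i\circ f=N$ on the orbit. The second says that the image of the orbit contains an $i$-witness. By (P3) they cannot both hold, so neither does.

Then (P4) makes $m_i\circ f$ a Borel proper $2$-coloring of $Z$, contrary to Fact 2.3. This proves Claim 2, and with it Theorem 4.1. ∎

## 5. Certifying that two integers differ

Call an involution $\pi$ of a $\Gamma$-space *local* if $\pi x=g_xx$ for a locally constant map $x\mapsto g_x\in\Gamma$. It lifts along any continuous equivariant map $p$ to the local involution $u\mapsto g_{p(u)}u$.

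The next lemma makes two bits agree as though they were joined by an edge, although the action remains free.

**Lemma 5.1 (Feedback).** *Let $\pi$ be a local involution of a $\Gamma$-space $X$. There are a $(\Gamma*\langle s\rangle)$-space $Y$ and a continuous $\Gamma$-equivariant map $p:Y\to X$ with the following property. For every Borel $y:Y\to2$ there is a continuous $\Gamma$-equivariant section $f$ of $p$ such that*
$$y(sf(x))=y(f(\pi x))\qquad\text{for all }x\in X.$$

*Proof.* Apply Proposition 3.1 to $Z_0=X$ and $Z_1=F$, with $\Gamma_1=\langle b\rangle\cong\mathbb Z$. Put $p=p_0$, let $\tilde\pi$ be the lift of $\pi$, and let $s$ act as $b\tilde\pi$.

A free $\Gamma$-action and a bijection $s$ generate a free action of $\Gamma*\mathbb Z$ exactly when the multigraph on $\Gamma$-orbits, with an edge from $\Gamma u$ to $\Gamma su$ for each $u$, is a forest. Since $\tilde\pi$ permutes each $\Gamma$-orbit, the multigraphs for $s$ and for $b$ are isomorphic. So the new action is free.

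Side $1$ forces $S=\{u:y(bu)=y(u)\}$. Otherwise side $0$ would force its complement, and gluing around side $1$ would give a Borel proper $2$-coloring of $F$. Gluing around side $0$ now gives a section $f$ with range in $S$. Thus
$$y(sf(x))=y(bf(\pi x))=y(f(\pi x)).\qquad∎$$

A *test* on $\Gamma$ is an equation, about a function $\nu:X\to\mathbb N$ and a point $x$, of one of the forms
$$\nu(gx)=0,\qquad \nu(gx)+\varepsilon=\nu(g'x)+\varepsilon',$$
where $g,g'\in\Gamma$ and $\varepsilon,\varepsilon'\in\{0,1\}$.

**Proposition 5.2.** *From finitely many tests on $\Gamma$ one can compute a problem $C$ with finite input alphabet on some $\Gamma*\mathbb F_n$, together with local conditions "the test $\theta$ is refuted at $x$" on inputs and outputs, such that:*

**(a)** *Every instance $X'$ has a solution and a function $\nu:X'\to\mathbb N$, both of Baire class bounded by an absolute finite constant, for which every test that is false at a point is refuted there.*

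**(b)** *Let $X$ be a $\Gamma$-space and let $\nu:X\to\mathbb N$ be continuous. There are an instance $X'$ and a continuous map $p:X'\to X$ with the following property. For every Borel solution on $X'$ there is a continuous $\Gamma$-equivariant section $f$ of $p$ such that no test true at $x$ is refuted at $f(x)$.*

*Proof.* **The problem.** Each test of the second form has two *orientations*, according to which side is written on the left. Add free generators $t$ and $e$, and one free generator $s_\eta$ for each oriented test $\eta$.

The input is a subset $M$. The output is a subset $L$ and bits $y_\eta,A_\eta,A'_\eta$. Write $y'_\eta(x)=y_\eta(s_\eta ex)$, and add bits modulo $2$. The rules are:

- If $x\in L$, then $tx\in M\cap L$.
- If $x\notin L$, then $A_\eta(x)=y_\eta(x)+1_M(tx)A_\eta(tx)$ and $A'_\eta(x)=y'_\eta(x)+1_M(tx)A'_\eta(tx)$.

The test $\nu(gx)=0$ is refuted at $x$ if $tgx\in M$. A test of the second form is refuted at $x$ if $gx$ or $g'x$ lies in $M\cup L$, or if one of its orientations $\eta=(g,\varepsilon,g',\varepsilon')$ satisfies
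$$A_\eta(gx)+(1-\varepsilon)y_\eta(gx)\ne A'_\eta(g'x)+(1-\varepsilon')y'_\eta(g'x).\tag{5}$$

Call $x$ a *counter of value $n$* if $x\notin M$, $tx,\dots,t^nx\in M$, and $t^{n+1}x\notin M$. In that case put
$$I_\varepsilon(x)=\{t^kx:1-\varepsilon\le k\le n\},$$
a set of size $n+\varepsilon$. These sets are disjoint for distinct counters, and they miss $L$ in every solution.

When $gx$ and $g'x$ are counters, write $I(x)=I_\varepsilon(gx)$ and $I'(x)=I_{\varepsilon'}(g'x)$. Then (5) says that
$$\sum_{z\in I(x)}y_\eta(z)\not\equiv\sum_{z\in I'(x)}y_\eta(s_\eta ez)\pmod 2.\tag{6}$$

**Proof of (a).** Let $L=\{x:t^nx\in M\text{ for all }n\ge1\}$. The points outside $M\cup L$ are exactly the counters. Let $\nu$ give their values, and put $\nu=0$ elsewhere.

Fix $\eta$. Consider all $x$ such that $gx$ and $g'x$ are counters and $|I(x)|>|I'(x)|$. For each of them, list the two sets in their natural order:
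$$I(x)=\{z_0,z_1,\dots\},\qquad I'(x)=\{z'_1,\dots,z'_l\}.$$
Call $z_0$ a *source*, and put $\phi(z_k)=s_\eta ez'_k$ for $1\le k\le l$. The sets $I(x)$ are disjoint, so this defines a partial function $\phi$.

Put $y_\eta(z)=1$ exactly when some iterate $\phi^n(z)$, $n\ge0$, is defined and is a source. Then $y_\eta(z_0)=1$, and $y_\eta(z_k)=y_\eta(s_\eta ez'_k)$ for $1\le k\le l$, and $y_\eta$ vanishes on the rest of $I(x)$. So (6) holds.

The rules determine $A_\eta$ and $A'_\eta$ off $L$ as finite sums. Set them to $0$ on $L$. Every false test is now refuted. The set $L$ is closed and $y_\eta^{-1}(1)$ is open, so all these functions have Baire class at most $2$.

**Proof of (b).** Let $X_0$ be the $(\Gamma*\langle t,e\rangle)$-space induced from $X$, and put
$$M=\{t^nx:x\in X,\ 1\le n\le\nu(x)\}.$$
This set is clopen, and each $x\in X$ is a counter of value $\nu(x)$.

Fix $\eta$. As $x\in X$ ranges over the points where $\eta$ is true, the sets $I(x)$ and $eI'(x)$ are all disjoint, and $|I(x)|=|I'(x)|$. Matching them in order, and fixing all other points, defines a local involution $\pi_\eta$ of $X_0$.

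List the oriented tests as $\eta_1,\dots,\eta_l$. Build $X_0\leftarrow X_1\leftarrow\dots\leftarrow X_l=X'$ by applying Lemma 5.1, at step $k$, to the lift of $\pi_{\eta_k}$ and the generator $s_{\eta_k}$. Pull $M$ back to $X'$. Let $p$ be the projection to $X_0$ followed by a continuous retraction onto $X$.

Given a Borel solution, choose sections $f_l,\dots,f_1$ in this order. At step $k$, apply the lemma to $y_{\eta_k}\circ f_l\circ\dots\circ f_{k+1}$. Let $f=f_l\circ\dots\circ f_1$. The sections above step $k$ commute with $s_{\eta_k}$, and those below it commute with the lifts of $\pi_{\eta_k}$. Hence
$$y_\eta(s_\eta f(z))=y_\eta(f(\pi_\eta z))\qquad\text{for all $\eta$ and all }z\in X_0.$$
If $\eta$ is true at $x\in X$, the two sums in (6) at $f(x)$ therefore agree term by term. Also, $f(x)$ is a counter of value $\nu(x)$ for every $x\in X$, so no other form of refutation applies to a true test. ∎

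## 6. Proof of the simulation theorem

**Lemma 6.1.** *From an effective problem $P$ on $\Gamma$ one can compute a problem $Q$ with finite input alphabet, on some $\Gamma*\mathbb F_n$, that simulates $P$.*

*Proof.* Let $W=\{w_1,\dots,w_m\}$. Take a register machine [Mi] with $k\ge m$ registers and start states $q_\lambda$, $\lambda\in\Lambda^W$, that halts from $(q_\lambda;\bar n,0,\dots,0)$ exactly when $(\bar n,\lambda)\in\mathcal F$. It has finitely many transitions $(q,\mathrm{op},q')$. Here $\mathrm{op}$ increments a register, decrements a positive register, or checks that a register is zero.

Add free generators $a$, $d_1,\dots,d_k$ and $b_\lambda$ to $\Gamma$, obtaining $\Gamma^+$. Consider a labeling $\sigma$ by transitions, "halt" and "blank", together with an integer labeling $\nu$.

The *state* of $x$ is the source state of the transition $\sigma(x)$, or the halting state if $\sigma(x)$ is "halt". Blank points have no state. The *registers* of $x$ are $(\nu(d_\ell x))_{\ell\le k}$.

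- A point $x$ is *correct* if $\sigma(x)$ is "halt", or if $\sigma(x)=(q,\mathrm{op},q')$, the state of $ax$ is $q'$, and $\mathrm{op}$ takes the registers of $x$ to those of $ax$.
- A point $x$ is *$\lambda$-initialized* if $b_\lambda x$ has state $q_\lambda$ and registers $(\nu(w_1x),\dots,\nu(w_mx),0,\dots,0)$.

Given $\sigma$ near $x$, each of these properties is either false or a conjunction of tests from a fixed finite list. Apply Proposition 5.2 to this list on $\Gamma^+$, obtaining $C$. Say that the property is *challenged* if $\sigma$ makes it false or one of its tests is refuted.

The input of $Q$ is $\sigma$ together with an input for $C$. The output is a solution of $C$, a $\Lambda$-labeling $c$, and a subset $O$, subject to the following rules.

- **(Q1)** If $x\in O$, then the correctness of $x$ is challenged, or $\sigma(x)$ is a transition and $ax\in O$.
- **(Q2)** If $\lambda=(c(wx))_{w\in W}$, then the $\lambda$-initialization of $x$ is challenged, or $b_\lambda x\in O$.

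*From $P$ to $Q$.* Given an instance of $Q$, take $\nu$ and a solution of $C$ from Proposition 5.2(a). Let $O$ be the set of $x$ that do not begin a sequence $x,ax,\dots,a^nx$ of correct points ending in "halt". Then (Q1) holds, and all these data have bounded finite Baire class.

Let $c$ solve $P$ with input $\nu$. A failure of (Q2) would give a genuine halting run on the pattern of $(\nu,c)$ at $x$, which is impossible. Lemma 2.1 now gives the upper bound on the rank and the transfer of $\sigma$-solvability.

*From $Q$ to $P$.* Given an instance $(X,\iota)$ of $P$, let $X^+$ be the induced $\Gamma^+$-space. Put $\nu=\iota$ on $X$. For each $x\in X$ and each $\lambda$ with $((\iota(wx))_w,\lambda)\in\mathcal F$, write the halting run on the points $a^nb_\lambda x$, and write its registers on the points $d_\ell a^nb_\lambda x$. All these points are distinct. Elsewhere use "blank" and $0$. Both $\sigma$ and $\nu$ are continuous.

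Apply Proposition 5.2(b) to $(X^+,\nu)$, and give $X'$ the additional input $\sigma\circ p$. Pull a Borel solution of $Q$ back along the section $f$. No written run, and none of their initializations, is challenged.

By (Q1) and backward induction from the halting point, no point of a written run lies in the pullback of $O$. By (Q2), $c\circ f$ solves $P$ on $X$. Since $f$ is continuous, $\operatorname{rk}P\le\operatorname{rk}Q$. ∎

**Lemma 6.2.** *From a problem $P$ on $\Gamma$ with finite input alphabet one can compute an LCL on some $\Gamma*\mathbb F_n$ that simulates it.*

*Proof.* We may assume that the input is a tuple of bits, and remove one bit at a time. So let the input alphabet be $\Sigma\times2$.

Define $Q$ on $\Gamma*\langle b\rangle$, with input $\iota$ valued in $\Sigma$. The solver must output a maximal independent set $I$ in the graph generated by $b$, together with a solution of $P$ for the input $(\iota,1_I)$.

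A greedy construction along a countable partition into clopen independent sets gives a clopen $I$. So $\operatorname{rk}Q\le\operatorname{rk}P$, and $\sigma$-solvability transfers.

Conversely, let $(X,(\iota,\varepsilon))$ be an instance of $P$. Apply Proposition 3.1 to $Z_0=X$ and $Z_1=F$. Give $Y$ the input $\iota\circ p_0$, and take a Borel solution of $Q$.

Side $1$ forces each of $I$ and $Y\setminus I$. Otherwise, gluing around side $1$ would produce a $b$-orbit on which $1_I$ is constant. Gluing around side $0$ therefore gives a continuous equivariant section $f$ of $p_0$ with $1_I\circ f=\varepsilon$. The pullback of the solution solves $P$ on $X$. Thus $\operatorname{rk}P\le\operatorname{rk}Q$. ∎

Theorem 2.2 follows from Lemmas 6.1 and 6.2, a computable embedding of the resulting free group into $\mathbb F_2$, and Lemma 2.1(3). ∎

## 7. Free groups

If $\mathcal S$ is given by a computable list of clauses, then $P_{\mathcal S}$ is effective. Theorems 4.1 and 2.2 then compute a $\sigma$-solvable LCL $\Pi_{\mathcal S}$ on $\mathbb F_2$ with
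$$\operatorname{ht}\mathcal S\le\operatorname{rk}\Pi_{\mathcal S}\le k+\operatorname{ht}\mathcal S\quad\text{for some finite }k.\tag{7}$$

**Proof of Theorem C.** Take the system with the two clauses $u<v$ and $v<u$, and apply (7) and Lemma 2.1(1). ∎

We use two classical facts [Mo, 4A and 4E].

- Every nonempty $\Pi^1_1$ set of reals has a $\Delta^1_2$ member.
- Every $\Pi^1_1$ subset of $2^\omega$ can be written, uniformly, as $\{z:{\prec_z}\text{ is well-founded}\}$. Here $m\prec_zn$ means that $(s,m,n)\in R$ for some $s\subset z$, for a computably enumerable set $R\subseteq2^{<\omega}\times\mathbb N^2$.

Given such an $R$, take variables $x_n$ for $n\in\mathbb N$, and $p_s,q_s$ for $s\in2^{<\omega}$. Impose the clauses
$$p_\emptyset<q_\emptyset,\qquad (q_s<p_s)\vee(p_{s0}<q_{s0})\vee(p_{s1}<q_{s1})\quad\text{for all }s,$$
$$(q_s<p_s)\vee(x_m<x_n)\quad\text{for all }(s,m,n)\in R.$$

An ordinal solution $\rho$ yields a $z$ with $\rho(p_s)<\rho(q_s)$ for all $s\subset z$. The map $n\mapsto\rho(x_n)$ is then strictly increasing for $\prec_z$. Conversely, suppose $\prec_z$ is well-founded. Use its rank function for the $x_n$, and arrange $p_s<q_s$ for $s\subset z$ and $q_s<p_s$ otherwise. This is a solution.

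To obtain a system with two sides, put all these variables in $V_0$. For each of them, say $v$, add a variable $v'\in V_1$ and the clause $v<v'$. Replace each original inequality $u<v$ by $u'<v$. New solutions restrict to old ones. An old solution $\rho$ gives the new solution $v\mapsto2\cdot\rho(v)$, $v'\mapsto2\cdot\rho(v)+1$. Call this system $\mathcal S_R$.

**Proof of Theorem A for $\mathbb F_n$.** Being a tuple of Borel codes for a solution on the universal instance is a $\Pi^1_1$ property, uniformly in the LCL. So $\mathsf{BOREL}(\mathbb F_n)$ is $\Sigma^1_2$.

Every $\Sigma^1_2$ sentence can be put effectively in the form "some $\prec_z$ is well-founded". By (7), it holds exactly when $\Pi_{\mathcal S_R}\in\mathsf{BOREL}(\mathbb F_2)$. Lemma 2.1(3) transfers this to $\mathbb F_n$. ∎

**Proof of Theorem B.** An LCL in $\mathsf{BOREL}(\mathbb F_2)$ has a solution on the universal instance with $\Delta^1_2$ Borel codes. The trees of these codes have rank below $\delta^1_2$, and hence so does the LCL.

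Conversely, let $\alpha<\delta^1_2$. Choose a $\Delta^1_2$ well-ordering $\lhd$ of $\mathbb N$ of type greater than $\alpha$. The property "$z_0$ is the characteristic function of $\lhd$" is $\Sigma^1_2$. So it has the form "$\prec'_{z_0\oplus z_1}$ is well-founded for some $z_1$".

Choose $R$ so that $\prec_{z_0\oplus z_1}$ is the disjoint union of $\prec'_{z_0\oplus z_1}$ and the relation coded by $z_0$. Some $\prec_z$ is well-founded, and every well-founded one contains a copy of $\lhd$. Thus $\alpha\le\operatorname{rk}\Pi_{\mathcal S_R}<\infty$. This proves the first assertion.

Finally, let $\alpha$ be infinite and computable. Take variables $(\beta,i)\in V_i$ for $\beta\le\alpha$, and clauses $(\gamma,1-i)<(\beta,i)$ for $\gamma<\beta$. This system has height $\alpha$. By (7), its LCL has rank exactly $\alpha$. ∎

## 8. Regular trees

An LCL on $d$-regular trees is a finite list of allowed isomorphism types of labeled rooted balls of a fixed radius. It lies in $\mathsf{BOREL}(T_d)$ if every $d$-regular acyclic Borel graph has a Borel labeling all of whose balls are allowed. This is effectively equivalent to the formalism with vertex and edge constraints on half-edge labels (see [C, §2]). No orientation or input is given.

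**Proof of Theorem A for $T_d$.** Every $d$-regular Borel forest has a Borel proper edge coloring with $2d-1$ colors [KST], and a Borel injection into $2^\omega$. So it suffices to test one lightface Borel forest: the space of rooted trees with such a coloring and an injective labeling, where adjacency moves the root. Hence $\mathsf{BOREL}(T_d)$ is $\Sigma^1_2$.

For hardness, let $\Delta$ be the free product of three groups of order two, with generators $\tau_3,\tau_5,\tau_7$. It contains $\mathbb F_2$, so it suffices to reduce $\mathsf{BOREL}(\Delta)$ to $\mathsf{BOREL}(T_d)$. Fix an LCL $\Pi$ on $\Delta$.

**Decoding a coloring.** Let $\chi$ be a proper vertex coloring of a $d$-regular forest by $\{0,\dots,d\}$. Call a vertex *dark* if its color is $0$ or $1$.

For an oriented edge $(x,x')$, consider the half-tree rooted at $x'$ that does not contain $x$. A vertex of this half-tree is *good* if each of its grandchildren has a dark grandchild. Call $(x,x')$ *closed* if $x'$ is good but none of its children or grandchildren is good. Let $M$ be the subforest of edges that are closed in neither direction.

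A *thread* is a path in $M$ whose interior vertices have $M$-degree $2$ and whose ends do not. A *node* is a vertex of $M$-degree $3$ from which threads of lengths $3$, $5$ and $7$ start. Join two nodes by a $\tau_k$-edge if a thread of length $k$ connects them. This gives a properly edge-colored forest, determined locally by $\chi$.

The LCL $\Pi^d$ asks for such a coloring $\chi$ and a labeling $c$. It requires the constraint of $\Pi$ at every node from which all the reduced words in $W$ can be followed.

Suppose that $\Pi\in\mathsf{BOREL}(\Delta)$. A Borel $\chi$ exists by [KST]. Attaching the missing branches of the Cayley tree extends the forest of nodes to a free Borel $\Delta$-action. Solving $\Pi$ there solves $\Pi^d$.

**Forcing a cut.** Identify the rooted $(d-1)$-ary tree with the set of words over $D=\{0,\dots,d-2\}$. Let $K$ be the finite subtree whose leaves are the words in
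$$D^2\,00\ \cup\ D^2\,1\,D^2\ \cup\ D^2\,01\,D^2.$$
None of these words is a prefix of another.

Suppose that the leaves in the first set are dark and the other leaves are not. Then the root is good. No word $w$ of length $1$ or $2$ is good, because $w01$ has no dark grandchild. So the edge entering the root is closed, whatever the remaining colors are.

**The converse.** Suppose that $\Pi^d\in\mathsf{BOREL}(T_d)$, and let $X$ be a $\Delta$-space. Let $T(X)$ be its Schreier graph with each $\tau_k$-edge replaced by a path of length $k$. Attach $d-\deg x$ copies of $K$ to each vertex $x$ of $T(X)$, by edges to their roots. Add unpaired half-edges, called *stubs*, to make all degrees $d$. Call the result $T^+(X)$.

The subdivision lengths are odd, so each stub has a unique nearest point of $X$. The set of stubs can thus be identified with $Z_0=X\times\mathbb Z/m$ for a fixed $m$. This is a space for the group $\Gamma_0=\Delta\times\mathbb Z/m$.

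Apply Proposition 3.1 with $Z_1=\Gamma_1=\{1,b\}$. Then $X'=p_0^{-1}(X\times\{0\})$ is a $\Delta$-space, and $Y$ is the set of stubs of $T^+(X')$. Join each stub $u$ to $bu$. Since $Y$ is free, the result is a $d$-regular Borel forest. Fix a Borel solution $(\chi,c)$ on it.

For each color $j$, side $1$ forces the set of stubs whose vertex does not have color $j$. Otherwise, gluing around side $1$ would give two adjacent vertices of color $j$.

Each leaf of $K$ has $d-1$ stubs. By excluding one color at each stub, we can confine its color to $\{0,1\}$ or to $\{2,3\}$, as we choose. At all other stubs we exclude an arbitrary color. Gluing around side $0$ then gives a continuous equivariant $f:X\to X'$ such that every copy of $K$ over $f(X)$ has the pattern of dark leaves described above.

All edges attaching these copies are therefore outside $M$. No oriented edge $(x,x')$ of $T(f(X))$ is closed, because some child or grandchild of $x'$ is the root of a copy of $K$ and so is good. Thus $T(f(X))$ is a union of components of $M$, and $c\circ f$ solves $\Pi$ on $X$. ∎

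## 9. Arbitrarily long hierarchies

**Proof of Theorem D.** The last system in Section 7 exists for every countable $\alpha$, although it need not be computable. By Theorem 4.1 there is a problem $P$ on $\mathbb F_2$, with input alphabet $\mathbb N$, such that $\alpha<\operatorname{rk}P<\infty$. We encode its forbidden set in a group.

Code patterns injectively and computably by integers $n\ge2$, and let $A$ be the set of codes of forbidden patterns. Put
$$w_n=g_{13}^n\cdots g_1^n,\qquad G=\langle g_1,\dots,g_{13}\mid w_n,\ n\in A\rangle.$$
A piece of $w_n$ has length at most $2n$, so the family of all $w_n$ satisfies $C'(1/6)$. By Greendlinger's lemma [LS, V.4], a nonempty reduced word that is trivial in $G$ contains more than half of a relator.

Hence $w_n=1$ exactly when $n\in A$. In that case no proper nonempty subword of $w_n$ is trivial, since both it and its cyclic complement would have to be longer than half of $w_n$.

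We modify Lemma 6.1, working over $\mathbb F_2*G$. Each transition now has a *direction* in $\{a,g_1,\dots,g_{13}\}$. This direction replaces $a$ in determining the next point of a run.

The machine first computes the code $n$ of its pattern, moving in direction $a$. It then passes exactly once through a state $q^*$, say at the point $z$. By counting down preloaded registers, it follows all but the last step of the path from $z$ to $w_nz$. It halts at $g_{13}^{-1}w_nz$, with $n$ in a fixed register.

Add outputs $\chi,\chi'$ with values in $\{0,1,2\}$. At a point $x$ whose correctness is not challenged, require the following.

- If $\sigma(x)$ is a transition, then $\chi'$ has the same value at $x$ and at the next point.
- If $\sigma(x)$ is "halt", then $\chi'(x)=\chi(g_{13}x)$.

In (Q1), allow one more alternative: $x$ has state $q^*$ and $\chi'(x)\ne\chi(x)$. Call the resulting problem $Q$.

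*Lower bound.* Write runs only for forbidden patterns, as before. Their points are distinct by the subword property. On each such run, $\chi'(z)=\chi(w_nz)=\chi(z)$. So the new alternative is unavailable, and the earlier proof gives $\operatorname{rk}P\le\operatorname{rk}Q$.

*Borel solvability.* Given an instance of $Q$, define $\nu$, $c$, $O$ and the solution of $C$ as before. Consider the points $z$ in state $q^*$ that lie on initialized, correct, halting runs, and let $n(z)$ be the code. The partial map $z\mapsto w_{n(z)}z$ is injective, because its value determines the halting point and hence $n(z)$.

The graph of this map has degree at most $2$. By [KST] there is a Borel $\chi$ with $\chi(z)\ne\chi(w_{n(z)}z)$ whenever $n(z)\notin A$. Put $\chi'(x)=\chi(g_{13}x')$ if $x$ begins a correct run that halts at $x'$, and put $\chi'(x)=0$ otherwise.

Add to $O$ all the points $z$ above with $n(z)\notin A$, and all points from which a correct run reaches one of them. The rules for $\chi'$ and (Q1) hold by construction. Rule (Q2) holds because no pattern of $(\nu,c)$ has its code in $A$.

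Thus $\alpha<\operatorname{rk}Q<\infty$. Lemma 6.2 turns $Q$ into an LCL with the same two bounds, on a finitely generated group $G*\mathbb F_n$. ∎
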